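# Faster Quantum Algorithms without QRAM for Collision Problems

Claude

*Autonomous unpublished manuscript*

**Abstract.** Without quantum random access memory (QRAM), the best known quantum algorithms use $\widetilde O(N^{2/5})$ gates to find a collision of a random function on $N$ points, and $\widetilde O(N^{6/7})$ gates to find one designated collision, as in element distinctness. We reduce these bounds to $\widetilde O(N^{3/8})$ and $\widetilde O(N^{4/5})$, using $\widetilde O(N^{1/4})$ and $\widetilde O(N^{2/5})$ qubits, respectively. We also reduce the cost of multi-target preimage search from $\widetilde O(N^{3/7})$ to $\widetilde O(N^{2/5})$. The common tool is a circuit that reflects about $r$ copies of a state with $\widetilde O(r+\sqrt r\,U)$ gates, where $U$ gates prepare one copy. It is a divide-and-conquer form of Grover's search in which all memory accesses together cost about as much as one scan of the memory.

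## 1 Introduction

Finding two inputs on which a function agrees is a basic task in algorithm design and cryptanalysis. Its quantum query complexity on $N$ points is $\Theta(N^{1/3})$ for two-to-one or random functions [9, 2, 21]. It is $\Theta(N^{2/3})$ for element distinctness, where there may be only one collision [3, 2]. The time-efficient algorithms attaining these bounds keep a large table and access it in superposition through QRAM. In an ordinary quantum circuit, each such access takes a number of gates roughly proportional to the size of the table [15], which cancels the speedup.

It is a long-standing question how much of the speedup survives when every gate is counted. To our knowledge, the best bounds so far are $\widetilde O(N^{2/5})$ for collision finding, due to Chailloux, Naya-Plasencia and Schrottenloher in 2017 [11], and $\widetilde O(N^{6/7})$ for a single collision, due to Jaques and Schrottenloher in 2020 [17]. We show that neither exponent is optimal.

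Throughout, $f$ is a function on $N$ points, and the *cost* of an algorithm is its total number of gates, queries and classical steps.

**Theorem 1.** *Suppose that $f$ has at least $N/4$ pairwise disjoint collisions. For every $1\le r\le N^{1/4}$, a collision can be found with bounded error and without QRAM at cost $\widetilde O(N^{2/5}r^{-1/10})$, using $\widetilde O(r)$ qubits and $\widetilde O((Nr)^{1/5})$ classical bits. In particular, cost $\widetilde O(N^{3/8})$ suffices.*

The hypothesis holds for every two-to-one function, for every function with at most $N/2$ values, and with high probability for a random function with $N$ values. Thus any efficiently computable compressing hash function with $w$-bit output admits a collision attack with $\widetilde O(2^{3w/8})$ gates. The next result needs no assumption on the number of collisions.

**Theorem 2.** *Fix $k\ge2$. For every $1\le r\le N^{k/(2k+1)}$, $k$-distinctness can be solved with bounded error and without QRAM at cost $\widetilde O(N^{k/2}/r^{k-3/2})$, using $\widetilde O(r)$ qubits. In particular, element distinctness has cost $\widetilde O(N/\sqrt r)$ for every $r\le N^{2/5}$, and hence cost $\widetilde O(N^{4/5})$. The bounds for $k=2$ also hold for claw finding and golden collision finding.*

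The tradeoff $N/\sqrt r$ is the one that Ambainis's algorithm attains with QRAM [3]. So this tradeoff does not need QRAM for any memory size up to $N^{2/5}$.

**Theorem 3.** *Let $f$ be a permutation. Given $m\le N^{2/5}$ distinct targets, a preimage of one of them can be found with bounded error and without QRAM at cost $\widetilde O(\sqrt N/m^{1/4})$, using $\widetilde O(\sqrt m)$ qubits.*

Table 1 compares the bounds. The improvements use many qubits and do not reach the query lower bounds; see Section 6.

**Table 1.** Algorithms without QRAM, up to polylogarithmic factors.

| Problem | Previous cost | Previous qubits | New cost | New qubits |
|---|---|---|---|---|
| Collision | $N^{2/5}$ [11] | $1$ | $N^{3/8}$ | $N^{1/4}$ |
| Element distinctness, claw, golden collision | $N^{6/7}$ [17] | $N^{2/7}$ | $N^{4/5}$ | $N^{2/5}$ |
| Preimage, given enough targets | $N^{3/7}$ [11] | $1$ | $N^{2/5}$ | $N^{1/5}$ |

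### 1.1 Related work

Brassard, Høyer and Tapp find a collision by applying Grover's search against a precomputed table [9]. Buhrman et al. solved element distinctness with $\widetilde O(N^{3/4})$ queries by nested amplitude amplification [10]. Ambainis obtained the optimal query bound by a quantum walk on sets of $r$ points [3]. In the formulation of Magniez, Nayak, Roland and Santha, about $\sqrt r$ steps of this walk implement a reflection about its initial state [18]. Each step makes a random access to the memory.

Grover and Rudolph [13] and Bernstein [6] questioned the memory costs of quantum collision algorithms, and Jaques and Schanck studied their gate counts [16]. Beals et al. showed that sorting networks can perform many memory accesses in parallel [5]. The accesses of a quantum walk, however, are sequential.

Chailloux et al. restricted the table to *distinguished points*, whose values have a prescribed prefix [11]. Such a point is expensive to generate, so one can afford a scan of the table for each point generated. Jaques and Schrottenloher combined distinguished points with a quantum walk and an outer search over the prefix [17]. We use both ideas. Our new ingredient is the reflection of Section 3.

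That reflection uses recursive amplitude amplification, a technique from the spatial search of Aaronson and Ambainis [1] and the bounded-error search of Høyer, Mosca and de Wolf [14]. Meng and Tupker avoid QRAM in dynamic programming for Steiner tree and set cover by shrinking a table between levels of a nested search [20]. Our recursion also touches less data at deeper levels.

On the side of lower bounds, Magniez and Zur proved tight query–space tradeoffs for label-symmetric algorithms [19]. For general algorithms, Ding et al. showed that $T$ queries and $S$ qubits of workspace find a collision of a random function with probability $O(T^{5/2}S/N)$ [12].

### 1.2 Overview of the algorithms

We ignore logarithmic factors in this overview.

#### 1.2.1 The collision problem

Declare a $1/t^2$ fraction of the values distinguished. Grover's search prepares a superposition $|\varphi\rangle$ of their preimages with $t$ gates. A list of $r$ such points contains a collision with probability about $r^2t^2/N$, and a sorting network tests this with $r$ gates. We apply amplitude amplification to $|\varphi\rangle^{\otimes r}$. If a reflection about this state takes $\rho\ge r$ gates, the total cost is
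$$rt+\frac{\sqrt N}{rt}\,\rho .$$

Undoing the preparation gives $\rho=rt$, and hence no speedup. The alternative is to search the $r$ memory cells for one that is *not* in the state $|\varphi\rangle$. Grover's search needs $\sqrt r$ tests of cost $t$, but fetching the cell for each test takes $r$ gates.

We share the fetches among the tests. The memory is divided into nine blocks, and one block, chosen in superposition, is moved to a fixed position and searched recursively. One round of amplitude amplification makes three recursive calls and recovers nearly all of the factor $9$ lost in choosing the block. This gives
$$\rho(r)=3\rho(r/9)+O(r),\qquad \rho(1)=t,$$
and so $\rho=O(r+\sqrt r\,t)$. For $r=t^2$ the total cost is $t^3+\sqrt N/t$, which is $N^{3/8}$ at $t=N^{1/8}$.

#### 1.2.2 The element distinctness problem

A single collision has a distinguished value with probability $1/t^2$. When it does, a list of $r=t^2$ distinguished points contains it with probability about $(t^4/N)^2$. The algorithm above then finds it at cost $t^3+N/t^2$. Amplifying over the choice of distinguished values multiplies the cost by $t$. The result is $t^4+N/t$, which is $N^{4/5}$ at $t=N^{1/5}$.

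### 1.3 Organization

Section 2 fixes the model and collects known tools. Section 3 constructs the reflection. Section 4 proves Theorem 1, and Section 5 proves Theorems 2 and 3. Section 6 states what remains open.

## 2 Preliminaries

### 2.1 Definitions and cost model

Let $N=2^n$ and $f\colon\{0,1\}^n\to\{0,1\}^w$, where $w=\mathrm{poly}(n)$. The notation $\widetilde O$ hides factors polynomial in $n$. We assume that $n$ is sufficiently large.

A *collision* is a pair $x\ne x'$ with $f(x)=f(x')$. The problems of Theorem 2 ask for the following objects, if they exist.

- *$k$-distinctness* asks for $k$ distinct points with the same value. The case $k=2$ is element distinctness.
- *Claw finding* asks for a collision whose points have different first bits. This encodes the equation $f_0(u)=f_1(v)$ by setting $f(c,u)=f_c(u)$.
- *Golden collision finding* asks for a collision accepted by a second oracle $g$. Here we assume a known bound $\mathrm{poly}(n)$ on the number of preimages of a value. A random function with $w=n$ satisfies the bound $n$ with high probability.

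The maximum number of disjoint collisions is $\sum_y\lfloor |f^{-1}(y)|/2\rfloor$. This is at least $N/4$ if $f$ has at most $N/2$ values. For a random function with $w=n$, with high probability $(1-2/e+o(1))N>N/4$ values have at least two preimages. This justifies the examples after Theorem 1.

An algorithm applies one- and two-qubit gates, measurements, and queries $|x,y\rangle\mapsto|x,y\oplus f(x)\rangle$. The qubits on which an operation acts are arbitrary, but they are specified classically. Each operation and each classical step has unit cost, and idle qubits are free, as in [17]. Passing to a finite universal gate set changes our bounds only by factors polynomial in $n$. Since all outputs can be verified, any constant success probability suffices.

We will use the inequality
$$1-(1-a)^m\ge ma/2\qquad(a\ge0,\ m\in\mathbb N,\ ma\le1).\tag{1}$$

### 2.2 Known classical tools

Batcher's network sorts $m$ records with $O(m\log^2m)$ comparators at fixed positions [4]. Hence a circuit of size $\widetilde O(m)$ evaluates $f$ on a list of $m$ points and sorts the pairs $(f(x),x)$. One further pass decides whether the list contains a collision, a claw, or $k$ distinct points with equal values. The list may contain repeated points.

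By reversible computation, the *phase oracle* of such a test has $\widetilde O(m)$ gates and qubits. It negates the accepted lists and returns its ancillas to zero.

A uniformly random affine map $h\colon\mathbb F_2^w\to\mathbb F_2^s$ has uniform and pairwise independent values. For $s=O(n)$ it can be stored and evaluated at cost $\widetilde O(1)$.

### 2.3 Amplitude amplification

**Theorem 4** (Boyer et al. [7], Brassard et al. [8]). *Let $\Pi$ be a projector and $|\psi\rangle$ a state with $\|\Pi|\psi\rangle\|=\sin\theta$, where $0<\theta\le\pi/2$. Let $G=(2|\psi\rangle\langle\psi|-I)(I-2\Pi)$. Then*
$$\Pi G^j|\psi\rangle=\frac{\sin((2j+1)\theta)}{\sin\theta}\,\Pi|\psi\rangle .$$
*If $J\sin2\theta\ge1$, the average of $\sin^2((2j+1)\theta)$ over $0\le j<J$ is at least $1/4$.*

Suppose we know only that $\sin^2\theta\ge\delta$. Put $J=\lceil\delta^{-1/2}\rceil$. With probability $1/2$ take $j=0$, and otherwise take $j$ uniformly from $\{0,\dots,J-1\}$. Measuring $\Pi$ on $G^j|\psi\rangle$ then succeeds with probability at least $1/8$. Indeed, the first choice suffices if $\theta\ge\pi/4$, and otherwise $\sin2\theta\ge\sin\theta\ge\sqrt\delta$. We call this procedure *amplification with parameter $\delta$*.

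### 2.4 Distinguished points

For an affine map $h$, let $D=\{x: h(f(x))=0\}$. We need a way of sampling from $D$ that does not require knowing $|D|$.

**Lemma 1.** *For every odd $t\ge1$ there is a circuit $V_{h,t}$, with $\widetilde O(t)$ gates on $\mathrm{poly}(n)$ qubits, that has the following property. If $|D|\le N/t^2$, then measuring the first $n$ qubits of $V_{h,t}|0\rangle$ gives each $x\in D$ with probability at least $t^2/(3N)$.*

*Proof.* Apply $(t-1)/2$ Grover iterations for $D$ to the uniform superposition. Let $\sin^2\theta=|D|/N$. By Theorem 4, each $x\in D$ has probability $\sin^2(t\theta)/|D|$. Since $t\theta\le t\frac\pi2\sin\theta\le\frac\pi2$, we have $\sin(t\theta)\ge\frac2\pi t\theta\ge\frac2\pi t\sin\theta$. The probability is therefore at least $4t^2/(\pi^2N)$. ∎

## 3 Grover's search over memory cells

Let $V$ be a circuit with $U$ gates, including queries, on $b$ qubits, and let $|\varphi\rangle=V|0^b\rangle$. A *cell* is a register of $b$ qubits.

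**Lemma 2.** *Let $r=9^d$, $0<\varepsilon<1/2$ and $R=2(|\varphi\rangle\langle\varphi|)^{\otimes r}-I$. There is a circuit $\widetilde R$ with*
$$O\big((rb+\sqrt r\,U)(d+2)^2\log(1/\varepsilon)\big)$$
*gates and $O(b+(d+2)^3\log(1/\varepsilon))$ ancillas such that, for every state $|\Psi\rangle$ of $r$ cells,*
$$\big\|\widetilde R\,|\Psi\rangle|0\rangle-(R|\Psi\rangle)|0\rangle\big\|\le\varepsilon .$$

*Proof.* Put $P_0=|\varphi\rangle\langle\varphi|$ and $P_1=I-P_0$. For a bit string $z$, put $P_z=\bigotimes_iP_{z_i}$. For strings of a fixed length, these projectors are mutually orthogonal and sum to the identity. The operator $R$ acts on the range of $P_z$ as $+1$ if $z$ is all zero, and as $-1$ otherwise. So our task is to compute the OR of $z$ coherently.

Let $\gamma=1/(d+2)$. For $0\le j\le d$ we define a circuit $A_j$ on $9^j$ cells and a work register $W_j$. Multiply controlled gates share $O(b+d)$ scratch qubits, which always return to zero and are omitted from the notation.

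The register $W_0$ is a single *flag* qubit. The circuit $A_0$ applies $V^{-1}$ to the cell, flips the flag unless the cell is $0^b$, and applies $V$. Thus $A_0=P_0\otimes I+P_1\otimes X$.

For $j\ge1$, the register $W_j$ consists of $W_{j-1}$, a four-qubit *index* and a *coin* qubit. Divide the cells into nine consecutive blocks of equal size. Let $E_j$ map the zero state of the index to the uniform superposition over $1,\dots,9$. Let $M_j$ exchange block $1$ with block $i$ when the index is $i\in\{2,\dots,9\}$, and do nothing otherwise. This takes $O(9^jb)$ gates. Define
$$B_j=M_jA_{j-1}M_jE_j,$$
where $A_{j-1}$ acts on block $1$ and $W_{j-1}$. In this way a single copy of $A_{j-1}$ serves all nine blocks. The circuit $A_j$ is given in Algorithm 1.

> **Algorithm 1.** The circuit $A_j$ for $j\ge1$.
> 1. Apply to the coin a rotation taking $|0\rangle$ to $\sqrt\gamma\,|0\rangle+\sqrt{1-\gamma}\,|1\rangle$.
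> 2. Apply $B_j$.
> 3. If the coin and the flag are both $1$, flip the sign.
> 4. Apply $B_j^{-1}$.
> 5. If the coin is $1$, apply $2|0\rangle\langle0|-I$ jointly to the index and $W_{j-1}$.
> 6. Apply $B_j$.

The reflection in Step 5 does not act on the cells. The coin occasionally switches the amplification off, which guards against overshooting when $z$ has many ones.

**Proposition 3.** *There are unitaries $A_{j,z}$ on $W_j$ such that $A_j=\sum_zP_z\otimes A_{j,z}$. Let $p_j(z)$ be the probability that the flag is $1$ in $A_{j,z}|0\rangle$. Then $p_j(0)=0$, and*
$$p_j(z)\ge(1-\gamma)^{2j}\gamma^2/3\qquad\text{for all }z\ne0 .$$

*Proof.* The case $j=0$ is immediate. Let $j\ge1$, and let $z^{(i)}$ be the part of $z$ in block $i$. For unused index values put $z^{(i)}=z^{(1)}$. By induction, $B_j=\sum_zP_z\otimes B_{j,z}$, where
$$B_{j,z}=\Big(\sum_i|i\rangle\langle i|\otimes A_{j-1,z^{(i)}}\Big)E_j .$$
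Steps 1, 3 and 5 act only on $W_j$, so $A_j$ has the stated form.

The flag of $B_{j,z}|0\rangle$ is $1$ with probability $q=\frac19\sum_{i=1}^9p_{j-1}(z^{(i)})$. If the coin is $0$, Steps 3–6 cancel. If it is $1$, they perform one iteration of Theorem 4. Hence
$$p_j(z)=\gamma q+(1-\gamma)\,q(3-4q)^2 .$$
For $z=0$ this is zero. Suppose $z\neq0$. If $q\ge\gamma/3$, the first term is at least $\gamma^2/3$. If $q<\gamma/3$, then $(3-4q)^2\ge9-24q\ge9(1-\gamma)$, and so
$$p_j(z)\ge(1-\gamma)^2\,9q\ge(1-\gamma)^2\max_ip_{j-1}(z^{(i)}).$$
Some $z^{(i)}$ is nonzero, so the induction hypothesis gives the bound. ∎

We return to the proof of Lemma 2. The size $a_j$ of $A_j$ satisfies $a_0=O(U+b)$ and $a_j\le3a_{j-1}+O(9^jb)$. Therefore
$$a_d=O\Big(3^d(U+b)+\sum_{j=1}^d3^{d-j}9^jb\Big)=O(\sqrt r\,U+rb).$$
Since $(1-\gamma)^d\ge1/e$, Proposition 3 gives $p_d(z)\ge\gamma^2/23$ for every $z\ne0$.

Let $\ell=\lceil46\gamma^{-2}\ln(2/\varepsilon)\rceil$. Let $A$ apply $A_d$ to the same cells $\ell$ times, each time with a separate work register. Then $A=\sum_zP_z\otimes A_{d,z}^{\otimes\ell}$. Let $Z$ flip the sign when at least one of the $\ell$ flags is $1$, and set
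$$\widetilde R=A^{-1}ZA=\sum_zP_z\otimes\widetilde R_z .$$
For $z=0$ we have $\widetilde R_z|0\rangle=|0\rangle$. For $z\ne0$,
$$\big\|\widetilde R_z|0\rangle+|0\rangle\big\|=\big\|(Z+I)A_{d,z}^{\otimes\ell}|0\rangle\big\|=2(1-p_d(z))^{\ell/2}\le\varepsilon .$$
The vectors $P_z|\Psi\rangle$ are orthogonal, so the squared error on $|\Psi\rangle|0\rangle$ is at most $\varepsilon^2\sum_z\|P_z|\Psi\rangle\|^2=\varepsilon^2$. The circuit has $O(\ell a_d)$ gates and $O(b+\ell(d+1))$ ancillas. ∎

We use the reflection in the following form. Let $\mu$ be the distribution obtained by measuring the first $n$ qubits of $|\varphi\rangle$.

**Lemma 4.** *Let $b=\mathrm{poly}(n)$, let $r\le N$ be a power of $9$, and let $2^{-\mathrm{poly}(n)}\le\delta\le1$. Consider a test on lists of $r$ points whose phase oracle has $C$ gates and $\widetilde O(r)$ qubits. There is an algorithm with $\widetilde O(r)$ qubits and cost*
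$$\widetilde O\Big(rU+\frac{r+\sqrt r\,U+C}{\sqrt\delta}\Big)$$
*that outputs a list. If $r$ independent samples from $\mu$ pass the test with probability at least $\delta$, then the output passes with probability at least $1/16$.*

*Proof.* Prepare $|\varphi\rangle^{\otimes r}$ and run amplification with parameter $\delta$. Replace each reflection about the initial state by $\widetilde R$ with $\varepsilon=1/(32J)$, reusing its ancillas.

In the exact computation these ancillas are always zero. Replace the reflections one at a time, from the last to the first. By Lemma 2, each replacement moves the final state by at most $\varepsilon$. The total change is at most $1/32$, so the success probability is at least $1/8-2/32=1/16$. ∎

## 4 Quantum algorithm for the collision problem

To obtain the whole tradeoff in Theorem 1, we compare the quantum list with a precomputed classical table. Round $r$ down to a power of $9$. Let $t$ be the least odd integer with $t\ge N^{1/5}r^{-3/10}$, and let $L=t\sqrt r$. Since $r\le N^{1/4}$, we have $t\ge\sqrt r$. Moreover,
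$$r\le L=\Theta\big((Nr)^{1/5}\big),\qquad Lt^2=O(N^{3/5}),\qquad rLt^2=L^3=O(N^{3/4}).\tag{2}$$
Choose $s$ with $2t^2\le2^s<4t^2$, and put $\beta=N/(256t^2)$.

> **Algorithm 2.** Finding a collision.
> 1. Search the uniform superposition of pairs for a collision, by amplification with parameter $\beta^2/(2N^2)$. Stop if one is found.
> 2. Choose a random affine map $h\colon\mathbb F_2^w\to\mathbb F_2^s$.
> 3. Prepare and measure $V_{h,t}|0\rangle$ a total of $L$ times. Store the points in a classical table, divided into $\lceil L/r\rceil$ parts of size at most $r$.
> 4. Apply Lemma 4 with $V=V_{h,t}$ and $\delta=L^3/(1200N)$. A list passes if its union with some part of the table contains a collision.
> 5. Sort the resulting list together with the table, and output a collision if there is one.

*Proof of Theorem 1.* Suppose first that some value has more than $\beta$ preimages. A uniform pair is then a collision with probability at least $\beta(\beta-1)/N^2\ge\beta^2/(2N^2)$, so Step 1 succeeds with constant probability. From now on, assume that every value has at most $\beta$ preimages.

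*The distinguished points.* Fix $N/4$ disjoint collisions, and let $K$ be the number of them contained in $D$. Put $\kappa=2^{-s}$, so that $\mathbb E|D|=\kappa N$ and $\mathbb EK=\kappa N/4$. Both $|D|$ and $K$ are linear combinations of the pairwise independent indicators of $h(y)=0$, with coefficients in $[0,\beta]$. Each therefore has variance at most $\beta$ times its mean. Chebyshev's inequality gives
$$\Pr[\,|D|>2\kappa N\,]\le\frac{\beta}{\kappa N}\le\frac1{64},\qquad \Pr[\,K<\kappa N/8\,]\le\frac{16\beta}{\kappa N}\le\frac14 .$$
So with probability at least $1/2$ we have $|D|\le N/t^2$ and $K\ge N/(32t^2)$. Fix such an $h$. By Lemma 1, $\mu(x)\ge t^2/(3N)$ for all $x\in D$.

*The table.* Call one of the $K$ collisions *hit* if the table contains one of its points. By (2), $L\le K/2$. Before each sample in Step 3, at least $K$ points therefore belong to collisions not yet hit. Whatever the earlier samples were, the next one hits a new collision with probability at least $Kt^2/(3N)\ge1/96$. The number of hit collisions thus stochastically dominates a binomial variable with parameters $L$ and $1/96$. It is at least $L/200$ with probability $1-o(1)$. Fix such a table.

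*The list.* Each hit collision contains a point of $D$ that collides with a table entry. These points are distinct, so their total probability under $\mu$ is at least $Lt^2/(600N)$. Any list containing one of them passes the test. By (1) and (2), $r$ independent samples pass with probability at least $rLt^2/(1200N)=\delta$. Hence Step 4 succeeds with probability at least $1/16$.

*The cost.* The phase oracle in Step 4 treats the parts of the table in turn. It writes a part into a register by NOT gates, tests it together with the list as in Section 2.2, adds the answer to a counter, and clears the register and the test's workspace. After the last part, it flips the sign if the counter is nonzero and reverses the computation. This takes $C=\widetilde O(L)$ gates and $\widetilde O(r)$ qubits.

Step 1 costs $\widetilde O(t^2)$ and Step 3 costs $\widetilde O(Lt)$. With $U=\widetilde O(t)$ in Lemma 4, the total is
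$$\widetilde O\Big(t^2+Lt+rt+(r+t\sqrt r+L)\sqrt{N/L^3}\Big)=\widetilde O\Big(Lt+\sqrt{N/L}\Big)=\widetilde O\big(N^{2/5}r^{-1/10}\big).$$
The classical memory is $\widetilde O(L)$. ∎

For $r=1$, Algorithm 2 is essentially the algorithm of [11]. Any number $N^{\Omega(1)}$ of qubits gives a strictly smaller exponent. The improvement ends at $r=N^{1/4}$, where the cost $r$ of moving and sorting the cells catches up with the cost $t\sqrt r$ of testing them.

## 5 Quantum algorithms for element distinctness and preimage search

### 5.1 Finding a single solution

**Lemma 5.** *Fix $k\ge2$, and let $r$ be a power of $9$ with $k\le r\le\sqrt N$. Suppose that distinct points $x_1,\dots,x_k$ have a common value $y$ with at most $N/(4r)$ preimages. Suppose that a test on lists of $r$ points has a phase oracle of size $\widetilde O(r)$ and accepts every list containing $x_1,\dots,x_k$. Then an accepted list can be found with constant probability, using $\widetilde O(r)$ qubits, at cost*
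$$\widetilde O\big(r^2+N^{k/2}/r^{k-3/2}\big).$$

*Proof.* Let $t=\sqrt r$, which is odd, and choose $s$ with $4r\le2^s<8r$. A *trial* chooses a random affine map $h\colon\mathbb F_2^w\to\mathbb F_2^s$ and applies Lemma 4 with $V=V_{h,t}$ and $\delta=(r^2/(12kN))^k$. Its cost is
$$\widetilde O\big(r^{3/2}+r(N/r^2)^{k/2}\big).\tag{3}$$

We have $h(y)=0$ with probability greater than $1/(8r)$. By pairwise independence,
$$\mathbb E\big[\,|D|\ \big|\ h(y)=0\,\big]\le\frac N{4r}+\frac N{2^s}\le\frac N{2r}.$$
By Markov's inequality, with probability at least $1/(16r)$ both $h(y)=0$ and $|D|\le N/t^2$ hold. In that case Lemma 1 gives $\mu(x_i)\ge r/(3N)$ for every $i$.

Take $k$ disjoint groups of $\lfloor r/k\rfloor\ge r/(2k)$ positions in the list. By (1), the $i$th group contains $x_i$ with probability at least $r^2/(12kN)$. These events are independent, so the hypothesis of Lemma 4 holds. A trial therefore succeeds with probability at least $1/(256r)$.

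To amplify the trial, we write it as a unitary circuit. Its random choices are $h$ and the iteration count $j$, which we prepare in superposition on $\mathrm{poly}(n)$ qubits. The circuit $V_{h,t}$ uses the description of $h$ as a read-only control. We lay out $J$ iterations and enable the $i$th only when $i\le j$. For this it suffices to control the central sign flips of the phase oracle and of $\widetilde R$, since the remaining gates cancel. For each value of $(h,j)$, the circuit acts exactly as analyzed above. It has size (3) and $\widetilde O(r)$ qubits.

Amplification with parameter $1/(256r)$ uses this circuit and its inverse $O(\sqrt r)$ times, with $\widetilde O(r)$ further gates each time. Multiplying (3) by $\sqrt r$ gives the bound. ∎

*Proof of Theorem 2.* Round $r$ up to a power of $9$ that is at least $k$. This changes $r$ by a constant factor, so $r=O(N^{k/(2k+1)})$. Hence $r\le\sqrt N$ and $r^2=O(N^{k/2}/r^{k-3/2})$, and the cost in Lemma 5 is the one claimed.

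For $k$-distinctness and claw finding, apply Lemma 5 with the tests of Section 2.2. For golden collisions, sort the list, mark repeated points, and sort again to move the marked entries to the end. Distinct points with equal values are now within distance $\mathrm{poly}(n)$, so all collisions in the list can be tested with $\widetilde O(r)$ queries to $g$. In each case, a solution is read off classically from an accepted list.

It remains to treat a solution whose value has more than $N/(4r)$ preimages. This does not occur for golden collisions. For the other problems we additionally run the following procedures.

For $k$-distinctness, sample $16kr$ uniform points and sort them. Until $k$ distinct preimages of that value have appeared, each sample is a new preimage with probability at least $1/(8r)$. The expected waiting time is at most $8kr$, so the procedure succeeds with probability at least $1/2$, at cost $\widetilde O(r)$.

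For claw finding, the value has a preimage with each first bit, so it yields at least $N/(4r)-1$ claws. Amplification over uniform pairs finds one at cost $\widetilde O(\sqrt{rN})$. This is $\widetilde O(N/\sqrt r)$ because $r\le\sqrt N$. ∎

### 5.2 Multi-target preimage search

*Proof of Theorem 3.* Let $r$ be the largest power of $9$ with $r^2\le m$, let $t=\sqrt r$, and choose $s$ with $r\le2^s<2r$. Some $s$-bit prefix $a$ is shared by at least $m/2^s>r/2$ targets. Find it by sorting, and keep $\lceil r/2\rceil$ of these targets.

Let $h(y)$ be the XOR of $a$ with the first $s$ bits of $y$. Since $f$ is a permutation, $|D|=N/2^s\le N/t^2$. By Lemma 1, the preimages of the kept targets have total probability at least $r^2/(6N)$ under $\mu$. By (1), a list of $r$ samples contains one of them with probability at least $\delta=r^3/(12N)$.

This event is tested with $\widetilde O(r)$ gates by sorting the values of the list together with the kept targets, each entry tagged with its origin. Lemma 4 gives the total cost
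$$\widetilde O\Big(m+r^{3/2}+r\sqrt{N/r^3}\Big)=\widetilde O\big(m+\sqrt N/m^{1/4}\big).$$
The second term dominates for $m\le N^{2/5}$. ∎

## 6 Remaining questions

We prove no new lower bound. Up to logarithmic factors, the cost without QRAM now lies between $N^{1/3}$ and $N^{3/8}$ for collision finding, and between $N^{2/3}$ and $N^{4/5}$ for element distinctness. We also leave open whether $N^{2/5}$ can be improved with only $\mathrm{poly}(n)$ qubits. Our bounds concern gate counts with free idle qubits and unrestricted connectivity. They give no improvement when the cost is depth times width.
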